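\documentclass[oneside,a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[top=3cm, bottom=2cm, left=1.5cm, right=1.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Lbb}{\mathbb{L}}
\newcommand{\Mbb}{\mathbb{M}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\mm}{\mathrm{m}}
\newcommand{\dd}{\;{\rm d}}
\newcommand{\de}{{\rm d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{\textsc{#1}}\par\smallskip}
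\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title{Potential theory and recurrence of geodesic flows in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a complete manifold with pinched negative curvature, whose curvature tensor has a bounded
derivative. We prove that its geodesic flow is conservative and ergodic for the Liouville measure if
and only if its Brownian motion is recurrent. This extends the criterion of Hopf, Tsuji and Sullivan
to variable curvature. The same criterion holds on every cover of a closed negatively curved manifold,
for all Gibbs measures with no homological drift. The proof solves a Poisson equation on the whole
manifold by an energy method, and then induces it on a compact set.
\end{abstract}

\maketitle

A Riemannian manifold $M$ carries two natural notions of recurrence. One is the recurrence of Brownian
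motion, in which case $M$ is called \emph{parabolic}. The other is the conservativity of the geodesic
flow $(\phi_t)$ on the unit tangent bundle $SM$, for the Liouville measure. In constant negative
curvature they coincide, by the work of Hopf, Tsuji and Sullivan~\cite{Hopf, Tsuji, Sullivan}. The
reason is that the Green function of hyperbolic space decays like the inverse of the area of spheres,
so both notions amount to the divergence of the same Poincar\'e series.

\smallskip

This coincidence disappears when the curvature varies. For a closed surface of nonconstant negative
curvature, the harmonic and visual measures at infinity are already mutually singular~\cite{Katok}.
What remains is a separate dichotomy for each invariant measure. Kaimanovich~\cite{Kaimanovich} showed
that parabolicity governs the invariant measure built from harmonic measures. Roblin~\cite{Roblin} and
Paulin, Pollicott and Schapira~\cite{PPS} showed that a Gibbs measure is conservative exactly when its
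own weighted Poincar\'e series diverges, which does not say on which manifolds this happens. The latter
question has been answered for abelian covers, by Fourier analysis~\cite{Rees, Guivarch, PollicottSharp}.
For general Galois covers, the best result we know of is due to Jaerisch~\cite{Jaerisch}, in a symbolic
setting: recurrence forces the deck group to be amenable. To our knowledge, it was not known whether
parabolicity governs the Liouville measure in variable curvature, even on Galois covers. Our main
result is that it does.

\begin{theorem}
\label{theo:Liouville}
Let $M$ be a complete connected Riemannian manifold of dimension at least $2$. Assume that its sectional
curvature lies between two negative constants, and that the covariant derivative of its curvature
tensor is bounded. Let $\mm$ be the Liouville measure on $SM$.
\begin{enumerate}[(i)]
\item If $M$ is parabolic, then $(SM,\mm,(\phi_t))$ is conservative and ergodic.
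\item Otherwise it is completely dissipative: almost every geodesic leaves every compact set.
\end{enumerate}
\end{theorem}

No symmetry is assumed, and the injectivity radius may tend to $0$. On covers, other measures can be
treated as well. An invariant measure $\mm_0$ for the geodesic flow of a closed manifold $M_0$ has
\emph{zero winding cycle} if $\int \theta(v) \dd \mm_0(v)=0$ for every closed $1$-form $\theta$. This
holds whenever $\mm_0$ is invariant under the flip $v \mapsto -v$, for instance for the measure of
maximal entropy.

\begin{theorem}
\label{theo:Gibbs}
Let $M_0$ be a closed negatively curved manifold, and $\mm_0$ the equilibrium state of a H\"older
potential on $SM_0$. Let $M$ be a connected cover of $M_0$, Galois or not, and $\mm$ the lift of $\mm_0$.
\begin{enumerate}[(i)]
\item If $M$ is parabolic and $\mm_0$ has zero winding cycle, then $(SM,\mm,(\phi_t))$ is conservative
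and ergodic.
\item If $M$ is not parabolic, then $(SM,\mm,(\phi_t))$ is completely dissipative.
\end{enumerate}
\end{theorem}

In both settings, conservativity is known to imply ergodicity~\cite[Chapters~5 and~7]{PPS}, so we only
have to decide between conservativity and dissipativity. The proof is quantitative. Given a ball
$K \subset M$, $\varepsilon>0$ and $T>0$, put
\begin{equation*}
\Gcal_\varepsilon(K) := \int_K (\varepsilon-\Delta)^{-1}\one_K \dd x,
\qquad
\Wcal_K(T) := \mm\{v : \text{the geodesic of } v \text{ meets } K \text{ during } [0,T]\}.
\end{equation*}
The manifold $M$ is parabolic if and only if $\Gcal_\varepsilon(K) \to +\infty$ as $\varepsilon \to 0$,
whichever ball is used~\cite{Grigoryan}.

\begin{theorem}
\label{theo:Wandering}
Let $\mm$ be as in Theorem~\ref{theo:Liouville}, or as in Theorem~\ref{theo:Gibbs} with zero winding
cycle. For every large enough ball $K$, there exists $C$ such that, for all $T \geq 1$,
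\begin{equation*}
C^{-1}\frac{T}{\Gcal_{1/T}(K)} \leq \Wcal_K(T) \leq C\frac{T}{\Gcal_{1/T}(K)}\, .
\end{equation*}
\end{theorem}

The last step of our proof uses an identity of P\`ene and Thomine~\cite{PeneThomine}. They regard a transfer operator $\Lcal$
as a Markov kernel, and observe that a solution of the Poisson equation $(I-\Lcal)g=f$, with $f$
supported on a set $B$, restricts to a solution of the Poisson equation of the system induced on $B$.
The returns to $B$ can therefore be read from a global solution. They work with systems known to be
recurrent, and propose to compute this solution by Fourier analysis on $\Z^d$-extensions. We use a
discounted form of their balayage identity to decide whether a system is recurrent, and we control
the global solution by an energy estimate.

\smallskip

That estimate, Proposition~\ref{prop:Energy}, is the main new ingredient. It is an inequality of
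Lasota--Yorke type~\cite{LasotaYorke} in which the weak norm is the Dirichlet form of $\Lcal$. Two other
devices are borrowed. Random motions along the weak stable foliation were studied by
Hamenst\"adt~\cite{Hamenstadt}, among others. The comparison of a non-symmetric kernel with a Dirichlet
form is classical for random walks~\cite{BLP}, and our centring condition is a continuous analog of
the one in~\cite{Mathieu}.

\smallskip

Section~\ref{sec:Operator} isolates the properties of $\mm$ that we need, and constructs $\Lcal$. The
Poisson equation is studied in Section~\ref{sec:Poisson}. In Section~\ref{sec:Induction} we induce it on
a ball and prove the three theorems. Section~\ref{sec:Applications} gives geometric and group-theoretic
consequences.

\section{A transfer operator for the geodesic flow}
\label{sec:Operator}

\subsection{Regular measures}

We rescale the metric so that the curvature lies in $[-\kappa^2,-1]$. Write $M=\Gamma\backslash X$, with
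$X$ the universal cover. Functions and measures over $M$ are identified with $\Gamma$-invariant ones
over $X$. The volume of a ball $D(x,r) \subset X$ is bounded above and below in terms of $r$. For
$F \geq 0$ invariant under the diagonal action of $\Gamma$ on $X^2$, we shall often use the identity
\begin{equation}
\label{eq:Transport}
\int_M \int_X F(x,y) \dd y \dd x = \int_M \int_X F(y,x) \dd y \dd x .
\end{equation}

Let $\pi : SX \to X$ be the projection, and $v^+ \in \partial X$ the forward endpoint of $v$. The bundle
$SX$ carries the Sasaki metric. Gromov products satisfy
$(a|c)_x \geq \min\{(a|b)_x,(b|c)_x\}-1$, and $d_x(\xi,\xi') := e^{-(\xi|\xi')_x}$ is a distance on
$\partial X$~\cite{Bourdon}. By the comparison theorems,
\begin{equation}
\label{eq:Angles}
\sin \frac{\angle_x(\xi,\xi')}{2} \leq d_x(\xi,\xi') \leq \Big(\sin \frac{\angle_x(\xi,\xi')}{2}\Big)^{1/\kappa},
\qquad d_y \leq e^{d(x,y)} d_x .
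\end{equation}
The letters $c$ and $C$ denote positive constants which depend only on $M$, on $\mm$ and on their
subscripts.

\begin{definition}
A Radon measure $\mm$ on $SX$, invariant under $\Gamma$ and under the flow, is \emph{regular} if there
exist $\alpha \in (0,1]$, probability measures $\lambda_x$ on $\partial X$ and measures $\mm_x^\xi$ on
$\{v : v^+=\xi\}$, measurable and $\Gamma$-equivariant in $(x,\xi)$, such that
$\mm=\int \mm_x^\xi \dd \lambda_x(\xi)$ for every $x \in X$, and:
\begin{enumerate}[(R1)]
\item $\lambda_y \leq C_r \lambda_x$ when $d(x,y) \leq r$, and every $d_x$-ball of radius $\delta$ has
$\lambda_x$-measure at least $c_\delta$.
\item $\mm_x^\xi(\pi^{-1}D(x,1)) \geq c$. If $\psi$ is Lipschitz and vanishes outside $\pi^{-1}D(x,3)$,
then the $\alpha$-H\"older norm of $\xi \mapsto \int \psi \dd \mm_x^\xi$ on $(\partial X,d_x)$ is at most
$C\|\psi\|_{\rm Lip}$. Both norms include the supremum.
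\item The functions
\begin{equation*}
\beta_R(x,y) := \sup_\xi \mm_x^\xi \{v : d(\pi v,x) \leq 3,\ d(\pi\phi_{-R}v,y) \leq 3\}
\end{equation*}
satisfy $\int_X \beta_R(x,y) \dd y \leq C$ and $\int_X \beta_R(x,y) \dd x \leq C$, uniformly in $R \geq 20$.
\end{enumerate}
The measure $\mm$ is \emph{centred} if, for every smooth compactly supported $1$-form $\theta$ on $M$,
\begin{equation}
\label{eq:Centred}
\Big| \int_{SM} \theta(v) \dd \mm(v) \Big| \leq C \int_M \sup_{D(x,1)} |\de\theta| \dd x .
\end{equation}
\end{definition}

The next two subsections check these properties. They consist of standard arguments.

\subsection{The Liouville measure}

\begin{lemma}
\label{lem:Liouville}
Under the hypotheses of Theorem~\ref{theo:Liouville}, the Liouville measure is regular and centred.
\end{lemma}

\begin{proof}
The left-hand side of~\eqref{eq:Centred} vanishes by flip invariance. Let $\sigma_x$ be the uniform
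probability on $S_xX$, and $\lambda_x$ its image under $v \mapsto v^+$. Up to normalisation,
$\mm=\de x \dd \lambda_x(\xi)$ on $SX \simeq X \times \partial X$.

\step{Density of the volume}

Let $U(v)$ be the second fundamental form, at $\pi v$, of the horosphere centred at $v^+$. We have
$1 \leq U \leq \kappa$. Along a geodesic, the second fundamental forms of spheres and horospheres solve a
Riccati equation, and two solutions which are at least $1$ approach each other at rate $e^{-2t}$ as one
moves away from the centres. Geodesics issued from vectors at distance $\delta$ stay
$Ce^{Ct}\delta$-close, and so do their curvature operators, by the bound on the derivative of the
curvature. Running the equation for a time $c\log(1/\delta)$ shows that $U$ is uniformly H\"older; see
also~\cite[Chapter~7]{PPS}. Hence $H(v) := \tr U(v)$ and $\Theta(v) := \det(U(v)+U(-v))$ are uniformly
H\"older, and bounded away from $0$ and $\infty$.

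\smallskip

For $v \in S_xX$ and $z=\pi\phi_tv$, write $\de z=\omega J(x,z) \dd t \dd \sigma_x(v)$, where $\omega$ is
the area of the Euclidean unit sphere. The function $J$ is symmetric. It equals $\det Y(t)$, where $Y$ is
the Jacobi tensor with $Y(0)=0$ and $Y'(0)=I$. Let $Z$ be the stable Jacobi tensor, given by $Z(0)=I$ and
$Z'=-UZ$. The constancy of the Wronskian reads $Y^*(Y'Y^{-1}+U)Z=I$. Moreover,
$Y'Y^{-1}=U(-\phi_tv)+O(e^{-2t})$ for $t \geq 1$. With $\int_x^z H := \int_0^t H(\phi_sv) \dd s$, we get
\begin{equation}
\label{eq:Jacobian}
\log J(x,z)=\int_x^z H-\log \Theta(\phi_tv)+O(e^{-2t}), \qquad t \geq 1 .
\end{equation}

\step{Visual measures}

Let $d(x,y) \leq r$. After a time shift of size at most $r$, the geodesics from $x$ and from $y$ to $z$
are $C_re^{-s}$-close at time $s$. Thus $\int_x^zH-\int_y^zH$ is bounded by $C_r$, and has a limit
$\log k(x,y,\xi)$ as $z \to \xi$. This limit is H\"older in $\xi$, with constant $C_r$. Indeed, if
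$(\xi|\xi')_x=t$, the rays towards $\xi$ and $\xi'$ are $C_re^{-t/2}$-close up to time $t/2$, and later
times contribute $O_r(e^{-ct})$ to either limit. By~\eqref{eq:Jacobian}, the ratio $J(x,z)/J(y,z)$ is
bounded by $C_r$ when $z$ is at distance at least $1$ from $x$ and $y$, and it tends to $k(x,y,\xi)$ as
$z \to \xi$.

\smallskip

For $\psi$ continuous on $X \cup \partial X$,
\begin{equation*}
\int \psi \dd \lambda_y=\lim_{T \to +\infty} \frac{1}{\omega T}\int_{D(y,T)} \frac{\psi(z)}{J(y,z)} \dd z .
\end{equation*}
The limit is unchanged if $D(y,T)$ is replaced by $D(x,T)$, which lies between $D(y,T-r)$ and $D(y,T+r)$.
Polar coordinates at $x$ then give $\de\lambda_y=k(x,y,\cdot) \dd \lambda_x$. We may therefore take
$\mm_x^\xi := k(x,y,\xi) \dd y$, where $y$ parametrises $\{v^+=\xi\}$. Properties (R1) and (R2) follow
from the bounds on $k$ and from~\eqref{eq:Angles}.

\step{Property (R3)}

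On $\{v^+=\xi\} \simeq X$, the flow has divergence $-H$, while $k(x,\cdot,\xi)$ grows like $\exp \int H$
along its orbits. So $\mm_x^\xi$ is flow-invariant. Let $v$ belong to the set which defines
$\beta_R(x,y)$, and put $x'=\pi v$ and $y'=\pi\phi_{-R}v$. Then $|d(x,y)-R| \leq 6$, and
\begin{equation*}
k(x,y',\xi)=k(x,x',\xi)\exp\Big(-\int_{y'}^{x'}H\Big) \leq \frac{C}{J(y',x')} \leq \frac{C}{J(x,y)} .
\end{equation*}
Integrating over $y' \in D(y,3)$ gives $\beta_R(x,y) \leq C J(x,y)^{-1}\one_{\{|d(x,y)-R| \leq 6\}}$.
The integral of the right-hand side in either variable is $12\omega C$.
\end{proof}

\subsection{Gibbs measures on covers}

\begin{lemma}
\label{lem:Gibbs}
The measure $\mm$ of Theorem~\ref{theo:Gibbs} is regular. It is centred if $\mm_0$ has zero winding cycle.
\end{lemma}

\begin{proof}
Normalise the potential $F$ to have zero pressure. We use the following description of
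$\mm$~\cite[Chapter~3]{PPS}. There are two $\pi_1(M_0)$-equivariant families $(\nu_x^\pm)$ of finite
measures with full support on $\partial X$, with $\nu_y^\pm \leq C_r\nu_x^\pm$ for $d(x,y) \leq r$. In the
Hopf coordinates $(\eta,\xi,t)$ based at any $x$,
\begin{equation*}
\mm=\rho_x(\eta,\xi) \dd \nu_x^-(\eta) \dd \nu_x^+(\xi) \dd t .
\end{equation*}
On geodesics passing within a given distance of $x$, the function $\log\rho_x$ is bounded and H\"older,
and the vector with coordinates $(\eta,\xi,t)$ is a H\"older function of $\xi$ for bounded $t$. Both
bounds are uniform in $x$. Finally, let $\Ocal_x(y)$ be the set of endpoints of the rays from $x$ which
meet $D(y,r_0)$, for a large fixed $r_0 \geq 6$. The shadow lemma states that $\nu_x^-(\Ocal_x(y))$ and
$\nu_y^+(\Ocal_y(x))$ are both comparable to $\exp\int_y^xF$.

\smallskip

Take $\lambda_x := \nu_x^+/\|\nu_x^+\|$ and $\mm_x^\xi := \|\nu_x^+\|\rho_x(\eta,\xi) \dd \nu_x^-(\eta) \dd t$.
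By compactness of $M_0$, the masses $\|\nu_x^\pm\|$ are bounded, and the $\nu_x^\pm$-measures of
$d_x$-balls of radius $\delta$ are bounded below. This gives (R1). It also gives the lower bound in (R2),
because the geodesic $(\eta,\xi)$ meets $D(x,1/2)$ when $\eta$ lies in a ball of fixed radius around the
point opposite to $\xi$ as seen from $x$. The H\"older bound in (R2) follows from the formula for
$\mm_x^\xi$. Next,
\begin{equation*}
\beta_R(x,y) \leq C\one_{\{|d(x,y)-R| \leq 6\}}\,\nu_x^-(\Ocal_x(y))
\leq C\one_{\{|d(x,y)-R| \leq 6\}}\,\nu_y^+(\Ocal_y(x)).
\end{equation*}
The points of a shell of width $12$ which are $r_0$-close to a given ray from its centre form a set of
bounded volume. So (R3) follows from Fubini's theorem.

\smallskip

Assume that the winding cycle vanishes. Let $\theta_0$ be the $1$-form on $M_0$ obtained by summing
$\theta$ over the sheets. By Hodge theory, there is a smooth form $\theta_1$ with
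$\de\theta_1=\de\theta_0$ and $\|\theta_1\|_\infty \leq C\|\de\theta_0\|_\infty$. Since
$\theta_0-\theta_1$ is closed,
\begin{equation*}
\Big|\int \theta \dd \mm\Big|=\Big|\int \theta_1 \dd \mm_0\Big|
\leq C\sup_{x_0 \in M_0}\sum_{x \mapsto x_0}|\de\theta|(x).
\end{equation*}
The preimages of $x_0$ are the centres of disjoint balls of fixed radius, whence~\eqref{eq:Centred}.
\end{proof}

\subsection{Construction of the operator}

From now on, $\mm$ is any regular measure. The geodesic flow itself dissipates no energy, so we blur the
base point of a vector while keeping its endpoint at infinity. Choose a smooth function
$\chi : [0,\infty) \to [0,1]$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$, and set
\begin{equation*}
a(x,w) := \frac{\chi(d(x,w))}{\int_X \chi(d(x,y)) \dd y} .
\end{equation*}
The function $a$ and its gradient are bounded, and $a \geq c$ where $d(x,w) \leq 2$. Given $R \geq 20$,
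define a $\Gamma$-invariant measure on triples $(w,v,w')$ by
\begin{equation*}
\de\Mbb := a(\pi v,w)\,a(\pi\phi_Rv,w') \dd w \dd \mm(v) \dd w' .
\end{equation*}
Integrals against $\Mbb$ are taken modulo $\Gamma$. As $\mm$ is flow-invariant, the pairs $(w,v^+)$ and
$(w',v^+)$ have the same distribution $\mu$ on $A := \Gamma\backslash(X \times \partial X)$, namely
\begin{equation*}
\de\mu=N(x,\xi) \dd \lambda_x(\xi) \dd x, \qquad N(x,\xi) := \int a(\pi v,x) \dd \mm_x^\xi(v).
\end{equation*}
By (R2), the function $N$ is uniformly H\"older in $\xi$, and $c \leq N \leq C$. Let
\begin{equation*}
p(x,y,\xi) := \frac{1}{N(x,\xi)}\int a(\pi v,x)\,a(\pi\phi_{-R}v,y) \dd \mm_x^\xi(v),
\qquad
\Lcal g(x,\xi) := \int_X p(x,y,\xi)\,g(y,\xi) \dd y .
\end{equation*}
Then $\Lcal$ is a Markov kernel which preserves $\mu$, and
\begin{equation}
\label{eq:Duality}
\langle \Lcal g,g' \rangle := \int_A \Lcal g \cdot g' \dd \mu=\int g(w,v^+)\,g'(w',v^+) \dd \Mbb .
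\end{equation}
In other words, $\Lcal$ is the transfer operator of the Markov chain $(w_n,\xi)_{n \geq 0}$ whose
transitions are given by $(w,v^+) \to (w',v^+)$ under $\Mbb$. We refer to it simply as \emph{the chain}.

\begin{lemma}
\label{lem:Kernel}
The kernel $p(x,y,\xi)$ vanishes unless $d(x,y) \leq R+6$. It satisfies $p \leq C$ and $p \leq C\beta_R$,
with $C$ independent of $R$, and
\begin{equation}
\label{eq:KernelHolder}
|p(x,y,\xi)-p(x,y,\xi')| \leq C_R\,d_x(\xi,\xi')^\alpha .
\end{equation}
If $p(x,y,\xi)>0$ and $d_x(\xi,\xi') \leq e^{-8}$, then $d_y(\xi,\xi') \leq e^{19-R}d_x(\xi,\xi')$.
\end{lemma}

\begin{proof}
The first assertions follow from the definitions and from (R2), since $\phi_{-R}$ is Lipschitz. Assume
that $p(x,y,\xi)>0$. Some geodesic towards $\xi$ meets $D(y,3)$, and meets $D(x,3)$ a time $R$ later.
Hence $d(x,y) \geq R-6$ and $(y|\xi)_x \leq 6$. If $(\xi|\xi')_x \geq 8$, Gromov's inequality forces
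$(y|\xi')_x \leq 7$. Therefore
\begin{equation*}
(\xi|\xi')_y-(\xi|\xi')_x=d(x,y)-(y|\xi)_x-(y|\xi')_x \geq R-19 . \qedhere
\end{equation*}
\end{proof}

The noise does not change the coarse behaviour of trajectories.

\begin{lemma}
\label{lem:Shadowing}
Let $R$ be large enough. Draw $v$ according to $\mm$ and $w_0$ with density $a(\pi v,\cdot)$, and run the
chain from $(w_0,v^+)$. Almost surely, there are times $0=t_0<t_1<\cdots$ such that
\begin{equation*}
d(w_n,\pi\phi_{t_n}v) \leq 4 \quad \text{and} \quad |t_{n+1}-t_n-R| \leq 7 \qquad \forall n \geq 0 .
\end{equation*}
\end{lemma}

\begin{proof}
Suppose that $t_n$ is constructed. There is a vector $v'$ with the same endpoint as $v$, such that
$d(\pi v',w_n) \leq 3$ and $d(\pi\phi_Rv',w_{n+1}) \leq 3$. The asymptotic vectors $v'$ and $\phi_{t_n}v$
have base points at distance at most $7$. So there is $|\tau| \leq 7$ with
$d(\pi\phi_Rv',\pi\phi_{t_n+\tau+R}v) \leq Ce^{-R} \leq 1$. Take $t_{n+1} := t_n+\tau+R$.
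\end{proof}

\section{Poisson equation and Dirichlet forms}
\label{sec:Poisson}

\subsection{The energy estimate}

We consider bounded Borel functions $g \in \Lbb^2(A,\mu)$ which are continuous in $\xi$. This class is
preserved by $\Lcal$. By~\eqref{eq:Duality}, the Dirichlet form of $\Lcal$ is
\begin{equation*}
\Ecal(g) := \langle (I-\Lcal)g,g \rangle=\frac12\int \big(g(w,v^+)-g(w',v^+)\big)^2 \dd \Mbb .
\end{equation*}
It only compares values of $g$ at a common point at infinity. We measure the variations of $g$ in each of
its two variables by
\begin{gather*}
S_r(g)^2 := \int_M\int_{D(x,r)}\int_{\partial X}\big(g(x,\xi)-g(y,\xi)\big)^2 \dd \lambda_x(\xi) \dd y \dd x, \\
h_g(x) := \sup_{\xi \neq \xi'}\frac{|g(x,\xi)-g(x,\xi')|}{d_x(\xi,\xi')^\alpha},
\qquad V(g) := \|h_g\|_{\Lbb^2(M)} .
\end{gather*}

\begin{lemma}
\label{lem:Leafwise}
For every $r \geq 1$, we have $S_r(g)^2 \leq C_r\,\Ecal(g)$.
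\end{lemma}

\begin{proof}
Extend $\Mbb$ by drawing a further point $w''$ with density $a(\pi v,\cdot)$. Comparing with the value at
$w'$, we find $\int (g(w,v^+)-g(w'',v^+))^2 \leq 8\Ecal(g)$. With respect to
$\de\lambda_w(\xi) \dd w'' \dd w$, the triple $(w,w'',v^+)$ has density
$\int a(\pi v,w)a(\pi v,w'') \dd \mm_w^\xi(v)$. By (R2), this is at least $c$ when $d(w,w'') \leq 1$,
which proves the case $r=1$.

\smallskip

If $d(x,y) \leq r+1/2$, then $D(x,r) \cap D(y,1)$ contains a ball of radius $1/4$. Insert a point of this
ball between $x$ and $y$, and average over it. With (R1) and~\eqref{eq:Transport}, we obtain
$S_{r+1/2}(g) \leq C_r(S_r(g)+S_1(g))$, and we conclude by induction.
\end{proof}

Hyperbolicity now turns this control in $x$ into a control in $\xi$.

\begin{proposition}
\label{prop:Energy}
If $R$ is large enough, then for every $g$ as above,
\begin{equation}
\label{eq:LasotaYorke}
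V(\Lcal g) \leq \frac12V(g)+C_R\,\Ecal(g)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $V(g)<+\infty$. Put $r := R+6$ and $\Omega(x,y) := \sup_\xi|g(x,\xi)-g(y,\xi)|$.

\step{Pointwise bound}

Since $p(x,\cdot,\xi)$ and $p(x,\cdot,\xi')$ both have integral $1$,
\begin{align*}
\Lcal g(x,\xi)-\Lcal g(x,\xi')
&=\int p(x,y,\xi)\big(g(y,\xi)-g(y,\xi')\big) \dd y \\
&\qquad+\int \big(p(x,y,\xi)-p(x,y,\xi')\big)\big(g(y,\xi')-g(x,\xi')\big) \dd y .
\end{align*}
When $d_x(\xi,\xi') \leq e^{-8}$, Lemma~\ref{lem:Kernel} bounds this difference by
$d_x(\xi,\xi')^\alpha\,\Lambda(x)$, where
\begin{equation*}
\Lambda(x) := Ce^{-\alpha R}\int \beta_R(x,y)h_g(y) \dd y+C_R\int_{D(x,r)}\Omega(x,y) \dd y .
\end{equation*}
The sphere $S_xX$ is connected. By~\eqref{eq:Angles}, any two points of $\partial X$ are thus joined by at
most $n_0$ steps of $d_x$-length at most $e^{-8}$, where $n_0$ depends only on $\kappa$. It follows that
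$h_{\Lcal g} \leq n_0\Lambda$.

\smallskip

By (R3), the Cauchy--Schwarz inequality and~\eqref{eq:Transport}, the kernel $\beta_R$ acts on
$\Lbb^2(M)$ with norm at most $C$, uniformly in $R$. For $R$ large, the first term of $n_0\Lambda$
therefore has norm at most $V(g)/4$. We fix such an $R$.

\step{Interpolation}

Let $d(x,y) \leq r$ and $\delta>0$. Compare the function $g(x,\cdot)-g(y,\cdot)$ with its
$\lambda_x$-average on a $d_x$-ball of radius $\delta$. By (R1) and~\eqref{eq:Angles},
\begin{equation*}
\Omega(x,y) \leq \delta^\alpha\big(h_g(x)+e^{\alpha r}h_g(y)\big)
+c_\delta^{-1/2}\,\|g(x,\cdot)-g(y,\cdot)\|_{\Lbb^2(\lambda_x)} .
\end{equation*}
Hence the second term of $n_0\Lambda$ has norm at most $C_R\delta^\alpha V(g)+C_Rc_\delta^{-1/2}S_r(g)$.
Choose $\delta$ so that $C_R\delta^\alpha \leq 1/4$, and apply Lemma~\ref{lem:Leafwise}.
\end{proof}

We fix $R$ so that Lemma~\ref{lem:Shadowing} and Proposition~\ref{prop:Energy} hold. Constants may depend
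on $R$ from here on.

\subsection{Solutions of the Poisson equation}

Let $K \subset M$ be a ball, and $B := \{(x,\xi) \in A : x \in K\}$. For $s \in [1/2,1)$, the discounted
Poisson equation
\begin{equation}
\label{eq:Poisson}
(I-s\Lcal)g_s=\one_B
\end{equation}
has the nonnegative solution $g_s := \sum_{n \geq 0}s^n\Lcal^n\one_B$. We are interested in the Abel sum
of the correlations,
\begin{equation*}
G_s := \langle g_s,\one_B \rangle=\sum_{n \geq 0}s^n\langle \Lcal^n\one_B,\one_B \rangle \geq \mu(B).
\end{equation*}
Write $\bar g_s(x) := \int g_s(x,\xi) \dd \lambda_x(\xi)$, so that $|g_s-\bar g_s| \leq h_{g_s}$. For a
function $u$ on $M$, put
\begin{equation*}
u^\sharp_r(x) := \Big(\int_{D(x,r)}(u(y)-u(x))^2 \dd y\Big)^{1/2}.
\end{equation*}
In what follows, $\|\cdot\|$ is the norm of $\Lbb^2(M)$.

\begin{lemma}
\label{lem:Solution}
For all $r \geq 1$, uniformly in $K$ and $s$,
\begin{equation}
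\label{eq:Apriori}
(1-s)\langle g_s,g_s \rangle+V(g_s)^2+\|(\bar g_s)^\sharp_r\|^2 \leq C_rG_s .
\end{equation}
Moreover, uniformly in $s$,
\begin{equation}
\label{eq:Flat}
\sup_B\Big|g_s-\frac{G_s}{\mu(B)}\Big| \leq C_K\sqrt{G_s}\, .
\end{equation}
\end{lemma}

\begin{proof}
Pairing~\eqref{eq:Poisson} with $g_s$ gives $(1-s)\langle g_s,g_s \rangle+s\,\Ecal(g_s)=G_s$. We have
$V(\one_B)=0$ and $\Ecal(\Lcal^n\one_B) \leq 2\mu(B)$, so~\eqref{eq:LasotaYorke} shows that
$V(\Lcal^n\one_B)$ is bounded in $n$. Thus $V(g_s)$ is finite. Since $V(g_s)=sV(\Lcal g_s)$, another
application of~\eqref{eq:LasotaYorke} yields $V(g_s)^2 \leq C\Ecal(g_s) \leq CG_s$. For every $\xi$,
\begin{equation*}
|\bar g_s(x)-\bar g_s(y)| \leq h_{g_s}(x)+h_{g_s}(y)+|g_s(x,\xi)-g_s(y,\xi)| .
\end{equation*}
Hence $\|(\bar g_s)^\sharp_r\| \leq C_r(V(g_s)+S_r(g_s))$, and Lemma~\ref{lem:Leafwise} completes the proof
of~\eqref{eq:Apriori}.

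\smallskip

The ball $K$ is the projection of a ball $D(o,\varrho) \subset X$. Let $D := D(o,\varrho+R+6)$, and let
$\ell$ be the mean of $\bar g_s$ on $D$. The projection $D \to M$ has bounded multiplicity. So, for
$x \in D(o,\varrho)$ and every $\xi$, Lemma~\ref{lem:Kernel} and~\eqref{eq:Apriori} give
\begin{equation*}
|\Lcal g_s(x,\xi)-\ell| \leq C\int_D\big(h_{g_s}+|\bar g_s-\ell|\big) \dd y \leq C_K\sqrt{G_s}\, .
\end{equation*}
By~\eqref{eq:Poisson}, the oscillation of $g_s$ on $B$ is at most $2C_K\sqrt{G_s}$. Its $\mu$-average on
$B$ is $G_s/\mu(B)$.
\end{proof}

\subsection{Comparison with the Laplacian}

\begin{proposition}
\label{prop:Comparison}
Let $\varepsilon := 1-s$. Uniformly in $K$ and $s$,
\begin{equation*}
G_s \leq C\big(\Gcal_\varepsilon(K)+\vol(K)\big).
\end{equation*}
If $\mm$ is centred, then also $G_s \geq c\,\Gcal_\varepsilon(K)$.
\end{proposition}

\begin{proof}
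We use the variational formula
\begin{equation}
\label{eq:Variational}
\Gcal_\varepsilon(K)=\sup_{u \in H^1(M)\setminus\{0\}}\frac{\big(\int_Ku \dd x\big)^2}{\varepsilon\|u\|^2+\|\nabla u\|^2} .
\end{equation}
As $M$ is complete, one may restrict the supremum to nonnegative, Lipschitz, compactly supported
functions. Such functions satisfy
\begin{equation}
\label{eq:Sharp}
\|u^\sharp_r\| \leq C_r\|\nabla u\| .
\end{equation}
Indeed, $u_r^\sharp(x)^2 \leq C_r\int_{S_xX}\int_0^r|\nabla u|^2(\pi\phi_tv) \dd t \dd \sigma_x(v)$ in
polar coordinates, and the Liouville measure is flow-invariant. Next, let
$Pu(x) := \int a(x,w)u(w) \dd w$. The operator $P$ is bounded on $\Lbb^2(M)$, takes values in smooth
functions and fixes the constants. Consequently,
\begin{equation}
\label{eq:Smoothing}
|Pu(x')-u(x)|+|\nabla Pu(x')| \leq C_r\,u^\sharp_{r+3}(x) \qquad \text{whenever } d(x,x') \leq r .
\end{equation}
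Write $g := g_s$, $G := G_s$ and $u_1 := P\bar g$.

\step{Upper bound}

By~\eqref{eq:Apriori} and~\eqref{eq:Smoothing},
$\varepsilon\|u_1\|^2+\|\nabla u_1\|^2+\|u_1-\bar g\|^2 \leq CG$. Since $g \geq 0$ and $N \leq C$,
formula~\eqref{eq:Variational} gives
\begin{equation*}
G \leq C\int_K\bar g \dd x \leq C\int_Ku_1 \dd x+C\sqrt{G\vol(K)}
\leq C\sqrt{G}\,\Big(\sqrt{\Gcal_\varepsilon(K)}+\sqrt{\vol(K)}\Big).
\end{equation*}

\step{Lower bound}

Let $u \geq 0$ be Lipschitz and compactly supported on $M$, and let $u_2 := Pu$. Pairing~\eqref{eq:Poisson}
with $u$ and using~\eqref{eq:Duality}, we get
\begin{equation}
\label{eq:Test}
c\int_Ku \dd x \leq \langle \one_B,u \rangle=\varepsilon\langle g,u \rangle+sI,
\qquad I := \int g(w,v^+)\big(u(w)-u(w')\big) \dd \Mbb .
\end{equation}
By~\eqref{eq:Apriori}, $\varepsilon\langle g,u \rangle \leq C\sqrt{G}\sqrt{\varepsilon}\|u\|$. We claim that
$|I| \leq C\sqrt{G}\|\nabla u\|$.

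\smallskip

Under $\Mbb$, the point $w$ has a bounded density. So has the pair $(w,w')$, which satisfies
$d(w,w') \leq R+6$. By~\eqref{eq:Sharp}, the function $u(w)-u(w')$ has norm at most $C\|\nabla u\|$ in
$\Lbb^2(\Mbb)$. By~\eqref{eq:Smoothing},
\begin{equation*}
|g(w,v^+)-u_1(\pi v)| \leq h_g(w)+C\bar g^\sharp_6(w),
\end{equation*}
and the right-hand side has norm at most $C\sqrt{G}$. We may thus replace $g(w,v^+)$ by $u_1(\pi v)$ in
$I$, with an error $O(\sqrt{G}\|\nabla u\|)$. After integration in $w$ and $w'$, what remains is
\begin{equation*}
\int u_1(\pi v)\big(u_2(\pi v)-u_2(\pi\phi_Rv)\big) \dd \mm(v)
=-\int_0^R\int u_1(\pi v)\,\de u_2(\phi_tv) \dd \mm(v) \dd t .
\end{equation*}
For $t \in [0,R]$ and any $w \in D(\pi v,3)$, inequality~\eqref{eq:Smoothing} gives
\begin{equation*}
|u_1(\pi v)-u_1(\pi\phi_tv)|\,|\de u_2(\phi_tv)| \leq C\,\bar g^\sharp_{R+6}(w)\,u^\sharp_{R+6}(w).
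\end{equation*}
The integral of the right-hand side against $\Mbb$ is again $O(\sqrt{G}\|\nabla u\|)$. By flow invariance,
\begin{equation*}
I=-R\int_{SM}\theta(v) \dd \mm(v)+O\big(\sqrt{G}\|\nabla u\|\big), \qquad \theta := u_1\,\de u_2 .
\end{equation*}
Finally, $\de\theta=\de u_1 \wedge \de u_2$ is bounded on $D(x,1)$ by $C\bar g^\sharp_4(x)u^\sharp_4(x)$.
The claim now follows from~\eqref{eq:Centred}.

\smallskip

Going back to~\eqref{eq:Test}, we obtain $(\int_Ku)^2 \leq CG(\varepsilon\|u\|^2+\|\nabla u\|^2)$, and we
take the supremum in~\eqref{eq:Variational}.
\end{proof}

\section{Induction and recurrence}
\label{sec:Induction}

\subsection{The balayage identity}

Let $\varphi_B := \inf\{n \geq 1 : w_n \in K\}$ be the first return time of the chain to $B$, where $w_n$
is projected to $M$. The discounted transfer operator of the induced chain is
\begin{equation*}
\Lcal_{B,s} := \sum_{n \geq 1}s^n\,\one_B\Lcal(\one_{B^c}\Lcal)^{n-1}\one_B .
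\end{equation*}
We also define the discounted escape probability and its integral:
\begin{equation*}
e_s(x,\xi) := 1-\Ebb_{(x,\xi)}(s^{\varphi_B}), \qquad E_s := \int_Be_s \dd \mu,
\end{equation*}
with the convention $s^\infty=0$. The next lemma is the identity of~\cite[Proposition~0.1 and
Lemma~1.6]{PeneThomine}, whose form for Markov chains is classical~\cite{Revuz}. It is stated
in~\cite{PeneThomine} for recurrent systems. Discounting removes the need for this assumption.

\begin{lemma}
\label{lem:Balayage}
The restriction of $g_s$ to $B$ solves $(I-\Lcal_{B,s})(g_s)_{|B}=\one_B$. In particular,
\begin{equation}
\label{eq:Balayage}
\int_Bg_s\,e_s \dd \mu=\mu(B).
\end{equation}
\end{lemma}

\begin{proof}
Outside $B$, Equation~\eqref{eq:Poisson} reads $g_s=s\Lcal(\one_Bg_s)+s\Lcal(\one_{B^c}g_s)$. Substitute
this identity repeatedly in the last term of $g_s=\one_B+s\Lcal(\one_Bg_s)+s\Lcal(\one_{B^c}g_s)$. After
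$n$ steps, the remainder is at most $s^n\sup g_s$, which proves the first assertion. By duality,
$\int_B\Lcal_{B,s}g_s \dd \mu=\int_Bg_s\,\Ebb_\cdot(s^{\varphi_B}) \dd \mu$, and~\eqref{eq:Balayage} follows
by integration over $B$.
\end{proof}

Since $g_s$ is nearly constant on $B$, this identity determines the mass which escapes from $B$.

\begin{corollary}
\label{cor:Escape}
Uniformly in $s \in [1/2,1)$, we have $c_K \leq E_sG_s \leq C_K$.
\end{corollary}

\begin{proof}
By~\eqref{eq:Flat} and the bound $G_s \geq \mu(B)$, we have $\sup_Bg_s \leq C_KG_s$.
With~\eqref{eq:Balayage}, this gives the lower bound. If $G_s$ exceeds a suitable constant depending on
$K$, then $\inf_Bg_s \geq G_s/(2\mu(B))$, and~\eqref{eq:Balayage} gives the upper bound. Otherwise, the
upper bound follows from $E_s \leq \mu(B)$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems~\ref{theo:Liouville} and~\ref{theo:Gibbs}]
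By Lemmas~\ref{lem:Liouville} and~\ref{lem:Gibbs}, the measure $\mm$ is regular, and it is centred in
case~(i) of either theorem. We couple the flow and the chain as in Lemma~\ref{lem:Shadowing}. The chain
then starts from $\mu$. Almost surely, it leaves every compact subset of $M$ if and only if the geodesic
does.

\step{Parabolic manifolds}

Let $K$ be any ball. Proposition~\ref{prop:Comparison} shows that $G_s \to +\infty$ as $s \to 1$. By
Corollary~\ref{cor:Escape}, $E_s \to 0$, so $\varphi_B$ is almost surely finite when the chain starts in
$B$. By stationarity, the event that the last visit to $B$ happens at a given time has measure zero. Hence
the chain started in $B$ visits $B$ infinitely often.

\smallskip

As $K$ is arbitrary, $\mm$-almost every geodesic returns to some compact set at arbitrarily large times.
For a positive, continuous and integrable function $\psi$ on $SM$, we thus have
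$\int_0^\infty\psi \circ \phi_t \dd t=+\infty$ almost everywhere. By Hopf's criterion, the flow is
conservative. It is then ergodic, as recalled in the introduction.

\step{Non-parabolic manifolds}

For every ball $K$, Proposition~\ref{prop:Comparison} shows that $G_s$ is bounded, so
$\sum_n\langle \Lcal^n\one_B,\one_B \rangle<+\infty$. By the Borel--Cantelli lemma, the chain started in
$B$ visits $B$ finitely many times. Letting $K$ increase to $M$, we see that the chain, and hence the
geodesic, almost surely leaves every compact set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:Wandering}]
We write $\asymp$ for a two-sided bound whose constants depend on the balls involved. We first record two
consequences of~\eqref{eq:Variational}. For $t \geq 1$,
$\Gcal_\varepsilon(K) \leq \Gcal_{\varepsilon/t}(K) \leq t\,\Gcal_\varepsilon(K)$. For two balls $K$ and
$K'$, we have $\Gcal_\varepsilon(K) \asymp \Gcal_\varepsilon(K')$ uniformly in $\varepsilon \leq 1$,
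because the means of $u$ on $K$ and $K'$ differ by $O(\|\nabla u\|)$ and
$\Gcal_\varepsilon \geq \Gcal_1>0$.

\smallskip

For $n \geq 2$, let $W_n(K)$ be the measure of the event that the chain, started from $\mu$, visits $K$
before time $n$. Decompose this event according to the last such visit. With $s=1-1/n$,
\begin{equation*}
W_n(K)=\int_B\Ebb_\cdot(\min\{\varphi_B,n\}) \dd \mu \asymp nE_s \asymp \frac{n}{G_s}
\asymp \frac{n}{\Gcal_{1/n}(K)} .
\end{equation*}
Here we used $1-s^k \asymp \min\{k/n,1\}$, then Corollary~\ref{cor:Escape}, then
Proposition~\ref{prop:Comparison}.

\smallskip

Let $K$ have radius $\varrho \geq 5$, and let $K^-$ and $K^+$ be the concentric balls of radii $\varrho-4$
and $\varrho+2R$. Lemma~\ref{lem:Shadowing} gives $W_n(K^-) \leq \Wcal_K(2Rn)$ and
$\Wcal_K(n) \leq W_n(K^+)$. This proves the theorem for $T \geq 4R$. For $T \in [1,4R]$, both sides are
bounded away from $0$ and $\infty$.
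\end{proof}

\begin{remark}[On the hypotheses]
The bound on the derivative of the curvature is only used in Lemma~\ref{lem:Liouville}. The condition on
the winding cycle cannot be dropped from Theorem~\ref{theo:Gibbs}(i). Indeed, $\Z$-covers are parabolic,
and by Birkhoff's theorem the flow is dissipative on such a cover as soon as it has a nonzero drift.
\end{remark}

\section{Applications}
\label{sec:Applications}

\subsection{Geometric criteria for ergodicity}

Parabolicity is preserved by bi-Lipschitz changes of metric, and by conformal changes in dimension $2$. It
also follows from a bound on the growth of the volume~\cite{Grigoryan}. Theorem~\ref{theo:Liouville}
transfers these facts to the geodesic flow.

\begin{corollary}
Among the metrics which satisfy the hypotheses of Theorem~\ref{theo:Liouville}, the ergodicity of the
Liouville measure depends only on the bi-Lipschitz class. On a surface, it depends only on the conformal
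class. It holds as soon as the balls of $M$ satisfy
\begin{equation*}
\int_1^{\infty}\frac{r \dd r}{\vol(D(o,r))}=+\infty,
\end{equation*}
and in particular if the volume grows at most quadratically.
\end{corollary}

\subsection{Covers and Poincar\'e series}

Let $M_0=\Gamma_0\backslash X$ be closed, and let $\Gamma$ be a subgroup of $\Gamma_0$. The cover
$\Gamma\backslash X$ is parabolic if and only if the simple random walk on a Schreier graph of
$\Gamma\backslash\Gamma_0$ is recurrent~\cite{Kanai}. By Varopoulos' theorem~\cite{Varopoulos}, a finitely
generated group has a recurrent Cayley graph if and only if it contains $\Z^d$ with finite index, for some
$d \in \{0,1,2\}$. So, for geodesic flows, Theorem~\ref{theo:Gibbs} replaces amenability by a sharp
condition.

\begin{corollary}
Let $M$ be a Galois cover of a closed negatively curved manifold. If the lift of some equilibrium state of
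a H\"older potential is conservative, then the deck group is virtually $\Z^d$ with $d \leq 2$. Conversely,
for such a deck group, the lift of every such equilibrium state with zero winding cycle is conservative
and ergodic.
\end{corollary}

Finally, let $h$ be the topological entropy of the geodesic flow of $M_0$. The lift of the measure of
maximal entropy comes from a $\Gamma$-equivariant conformal density of dimension $h$. For non-elementary
$\Gamma$, such a measure is conservative if and only if the Poincar\'e series of $\Gamma$ diverges at
$h$~\cite{Roblin}. For elementary $\Gamma$, the series converges and the flow is dissipative. Hence:

\begin{corollary}
For every subgroup $\Gamma$ of $\Gamma_0$, the series $\sum_{\gamma \in \Gamma}e^{-h\,d(o,\gamma o)}$
diverges if and only if the Schreier graph of $\Gamma\backslash\Gamma_0$ is recurrent. In particular, this
property does not depend on the negatively curved metric chosen on $M_0$.
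\end{corollary}

\end{document}
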